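\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\SLt}{\widetilde{\operatorname{SL}(2,\RR)}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\proofstep}[1]{\par\medskip\noindent\textbf{#1}\par\nobreak\smallskip}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

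\begin{document}

\title{Under Ricci flow, a Seifert manifold can come apart}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study immortal Ricci flows on arbitrary closed three-manifolds. The
diameter is always $O(\sqrt t\log t)$, and it has exactly this order if the
manifold admits no locally homogeneous metric. Every two-dimensional
Gromov--Hausdorff limit of $(M,t^{-1}g(t))$ is a hyperbolic orbifold of finite
area, over which the lifted blowdown flows converge to the expanding soliton
$\HH^2\times\RR$. The bound $O(\sqrt t)$, proved by Lott for the Thurston types
$\RR^3$, $\Nil$ and $\Sol$, is false for the two remaining types
$\HH^2\times\RR$ and $\SLt$. For both types we construct flows whose diameter
has order $\sqrt t\log t$ and which split the manifold along tori that do not
belong to its geometric decomposition.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
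\tableofcontents

\section{Introduction}

\subsection{Main results and geometric setting}

A Ricci flow is \emph{immortal} if it is smooth for all $t\in[0,\infty)$. By
Bamler's work \cite{Bamler}, long-time questions about three-dimensional Ricci
flow reduce to questions about immortal flows. Call a closed three-manifold
\emph{geometric} if it admits a locally homogeneous metric.

For manifolds of type $\RR^3$, $\Nil$ or $\Sol$, Lott \cite{Lott26} proved that
the diameter is $O(\sqrt t)$ and that the blowdown flows, lifted to the
universal cover, converge to a homogeneous expanding soliton. He raised the
possibility that the diameter is $O(\sqrt t)$ exactly when the manifold is
geometric. Only the types $\HH^2\times\RR$ and $\SLt$ were undecided. Our first
theorem applies to all closed three-manifolds. Our second shows that its
diameter bound is attained in both undecided types.

\begin{theorem}[Main theorem]\label{thm:main}
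Let $g(t)$ be an immortal Ricci flow on a closed connected three-manifold $M$.
\begin{enumerate}
\item There is $C<\infty$ such that $\diam(M,g(t))\leq C\sqrt t\log t$ for all
large $t$.
\item If $M$ is not geometric, there is $c>0$ such that
$\diam(M,g(t))\geq c\sqrt t\log t$ for all large $t$.
\item Suppose that $M$ is not of type $\RR^3$, $\Nil$ or $\Sol$. Let $Y$ be a
pointed Gromov--Hausdorff limit of $(M,t_i^{-1}g(t_i),x_i)$, where
$t_i\to\infty$. Then $Y$ is
\begin{enumerate}
\item a complete three-manifold of curvature $-\frac14$ and finite volume,
\item a complete two-orbifold of curvature $-\frac12$ and finite area, or
\item a line or a ray.
\end{enumerate}
In case \textup{(b)}, the lifted flows
$(\widetilde M,t_i^{-1}\widetilde g(t_it),\widetilde x_i)$ converge in the
pointed Cheeger--Hamilton sense to the expanding soliton solution
\[
 (\HH^2\times\RR,\;2t\,g_{\HH^2}+dz^2),\qquad t>0.
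\]
\item In the setting of \textup{(3)}, there are nonempty sets
$\mathcal P(t)\subset M$ of bounded cardinality such that case \textup{(c)}
occurs exactly when $t_i^{-1/2}d_{g(t_i)}(x_i,\mathcal P(t_i))\to\infty$. If
$M$ has type $\HH^2\times\RR$ or $\SLt$, case \textup{(a)} does not occur.
\end{enumerate}
\end{theorem}

A closed orientable manifold of type $\HH^2\times\RR$ or $\SLt$ is Seifert
fibered over a hyperbolic orbifold $\Sigma$ whose singularities are cone
points. A \emph{splitting system} is a nonempty finite family $\mathcal C$ of
disjoint two-sided simple closed curves in the regular part of $\Sigma$ with
two properties: the complementary components $\Sigma_1,\ldots,\Sigma_n$ have
negative orbifold Euler characteristic, and the two sides of each curve lie in
different components.

\begin{theorem}[Splitting of Seifert manifolds]\label{thm:split}
Let $M$ be a closed connected orientable manifold of type $\HH^2\times\RR$ or
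$\SLt$, and let $\mathcal C$ be a splitting system in its base. There is an
immortal Ricci flow $g(t)$ on $M$ with the following properties.
\begin{enumerate}
\item For some $c>0$ and all large $t$, $\diam(M,g(t))\geq c\sqrt t\log t$.
\item There are points $x_1,\ldots,x_n\in M$ such that $(M,t^{-1}g(t),x_j)$
converges, as $t\to\infty$, to $\Sigma_j$ with a complete metric of curvature
$-\frac12$ and finite area.
\item There is a fixed basepoint in $\widetilde M$ at which some sequence of
lifted blowdown flows converges to a flow that is not homogeneous.
\item The smallest Ricci eigenvalue satisfies
$\liminf_{t\to\infty}t\min_M\Ric_{g(t)}<-\frac12$.
\end{enumerate}
\end{theorem}

For example, $\mathcal C$ can be one separating essential curve on a closed
oriented surface of genus at least two, and $M$ can be any oriented circle
bundle over that surface. On the trivial bundle our flow is a warped product.
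Combining these examples with \cite{Lott26} and with Perelman's work on the
hyperbolic case \cite{Perelman} decides the diameter question for every
geometry.

\begin{corollary}[The diameter question]
Among the six aspherical Thurston geometries, those for which every immortal
Ricci flow on every closed manifold of that type has diameter $O(\sqrt t)$ are
exactly $\RR^3$, $\Nil$, $\Sol$ and $\HH^3$.
\end{corollary}

\subsection{Previous work and the diameter question}

Lott \cite{Lott10} identified the blowdown limits under the two assumptions
$|\Rm|=O(t^{-1})$ and $\diam=O(\sqrt t)$. Bamler \cite{Bamler} proved that the
first assumption always holds. He also decomposed each late time slice into
hyperbolic pieces, collapsed Seifert pieces and long torus necks. This
decomposition is the main input to Theorem~\ref{thm:main}. It does not bound
the lengths of the necks or identify the metrics on the bases of the Seifert
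pieces. Case (a) of Theorem~\ref{thm:main}(3) goes back to Hamilton
\cite{Hamilton99} and Perelman \cite{Perelman}.

Theorem~\ref{thm:main}(3) shows that the bases subconverge to metrics of
curvature $-\frac12$, as Bamler proposed after \cite[Question~1.8]{Bamler}.
Theorem~\ref{thm:split} gives negative answers to his Questions~1.6, 1.7 and
1.9. These ask whether the decomposition can be chosen minimal, whether a
geometric manifold has diameter $O(\sqrt t)$, and whether the curvature
asymptotically obeys the bounds of the homogeneous models.

For warped products over a surface of negative Euler characteristic, Lott and
\v{S}e\v{s}um \cite[Theorem~1.1(iv)]{LS} proved that the thick part of the base
becomes hyperbolic. Our examples show that their restriction to the thick part
is necessary. Recent results on flows with symmetry in other settings are in
\cite{GW,Wood}.

\subsection{The three arguments}

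The examples are circle-invariant. Let $u$ be the logarithm of the fiber
length. We start with a hyperbolic base that has a separating geodesic of small
length $\ell$, and let $u$ change by $\delta$ across it. The Dirichlet energy
of $u$ is then about $\delta^2\ell$. In logarithmic time it dissipates at a
rate of at least $\int|\nabla u|^4$, by an identity from \cite{LS}. A trace
inequality on the collar bounds this rate below by $c\delta^4\ell$, so the
energy decays like a power of $t$. If $\ell$ starts small enough, too little
heat crosses the collar to remove the change in $u$. The energy can then decay
only because $\ell$ does. Collar degeneration driven by a map is also known for
variants of Teichm\"uller harmonic map flow \cite{RR}.

A two-dimensional blowdown limit has an exact symmetry and a base of finite
area, possibly noncompact. We apply Lott's modification
\cite[Section~4.2.3]{Lott10} of the expander entropy of Feldman, Ilmanen and Ni
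\cite{FIN}, evaluated at its critical density. That density is bounded above
and below, so the monotonicity formula controls the whole base. Integral
identities show that the entropy already has its extremal value in the infinite
past.

On an exactly torus-invariant neck, the maximum principle of \cite{LS} prevents
the normalized length from growing except at the ends. As in \cite{Lott26}, the
difficulty is that Bamler's symmetry error may decay arbitrarily slowly. We
bound that error by the size of the tori. A Liouville theorem then shows that
the size decays polynomially in the distance from the pieces or in $\log t$,
whichever is smaller. The errors become integrable along the neck.

\subsection{What remains open}

For a general flow we do not prove that the limit orbifolds are independent of
the sequence of times, and we do not classify the lifted limits in case (c). We
also do not decide whether the bound $O(\sqrt t)$ always holds over the small
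bases that have no splitting system, such as a torus with one cone point.

\subsection{Organization and conventions}

Section~\ref{sec:inputs} states the results that we quote.
Sections~\ref{sec:limits} and~\ref{sec:rigidity} describe the blowdown limits.
Sections~\ref{sec:necks} and~\ref{sec:lower} prove the two diameter bounds.
Section~\ref{sec:split} proves Theorem~\ref{thm:split}; from the earlier
sections it needs only Subsection~\ref{sub:killing} and Lemma~\ref{lem:inj}.
Section~\ref{sec:proof} assembles Theorem~\ref{thm:main}.

We put $\tau=\log t$ and $g_\tau=t^{-1}g(t)$. This family solves the
\emph{normalized Ricci flow} equation
\begin{equation}\label{eq:nrf}
 \partial_\tau g_\tau=-2\Ric-g_\tau.
\end{equation}
Distances and balls for $g_\tau$ are written $d_\tau$ and $B_\tau$. The
positive constants $c$ and $C$ may differ at each occurrence and never depend
on time.

\section{Inputs from earlier work}\label{sec:inputs}

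This section records Bamler's theorems in normalized form, fixes a finite
cover, and lists the formulas for metrics with symmetry.

\subsection{Bamler's estimate and decomposition}

The first statement combines \cite[Corollaries~1.2 and~1.3]{Bamler} with Shi's
estimates \cite{Shi}.

\begin{proposition}[Type-III estimate]\label{prop:III}
If a closed three-manifold carries an immortal Ricci flow, then it is
aspherical, and $|\nabla^k\Rm|_{g_\tau}\leq C_k$ for all $k\geq0$ and
$\tau\geq0$.
\end{proposition}

The second is the part of \cite[Theorem~1.4(e)]{Bamler} that we use. In it,
$o(1)$ refers to $\tau\to\infty$.

\begin{proposition}[Necks and pieces]\label{prop:bamler}
Let $g(t)$ be an immortal Ricci flow on a closed connected orientable
three-manifold $M$ that is not of type $\RR^3$, $\Nil$, $\Sol$ or $\HH^3$.
There is $A_0<\infty$, and for each $\mu>0$ there are $a,B>0$, such that the
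following holds for all large $\tau$. There is a metric $g'_\tau$ that is
$(1+\mu)$-bilipschitz to $g_\tau$ and $\mu$-close to it in $C^{[1/\mu]}$. There
are finitely many disjoint subsets of $M$, the \emph{$\mu$-necks}; the closures
of the components of their complement are the \emph{$\mu$-pieces}. They have
these properties.
\begin{enumerate}
\item A neck is $\TT^2\times I$ or a twisted interval bundle over the Klein
bottle. Its tori are incompressible and its diameter exceeds $1/\mu$. On a neck
$\TT^2\times I$, the metric $g'_\tau$ is $\TT^2$-invariant, with orbits of
diameter less than $\mu$.
\item Every piece has diameter less than $B$ and is hyperbolic or Seifert.
\item The hyperbolic pieces correspond to the hyperbolic components in the
geometric decomposition of $M$. Each has volume greater than $a$ and is
$o(1)$-close, in every $C^k$, to a truncation of its component, scaled to
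curvature $-\frac14$.
\item On a Seifert piece, $g'_\tau-g_\tau=o(1)$ in $C^{[1/\mu]}$. The fibers
have diameter $o(1)$ and are the orbits of a local circle action that preserves
$g'_\tau$. Their geodesic curvature and the curvature of the base orbifold are
bounded by $B$. Each base has area greater than $a$, and the sum of these areas
is less than $A_0$.
\end{enumerate}
\end{proposition}

We always take $\mu\leq1/100$. For fixed $\mu$, the number of pieces is
positive and bounded. The pieces are $\pi_1$-injective, because their boundary
tori are incompressible.

Let $W$ be a Seifert piece and let $\widetilde W\subset\widetilde M$ be a
component of its preimage. We use the following standard facts
\cite[Section~3]{Scott}. The local circle action lifts to a free proper
$\RR$-action on $\widetilde W$. Its generator $V$ can be normalized so that the
time-one map is the class $\gamma$ of a regular fiber. The quotient
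$\widetilde W/\RR$ is a contractible surface, on which
$\pi_1(W)/\langle\gamma\rangle$ acts effectively with the base orbifold as
quotient. The curvature bounds in (4) and O'Neill's formula give
\begin{equation}\label{eq:V}
 |\nabla V|\leq C(\mu)|V|.
\end{equation}

\subsection{The working cover}\label{sub:cover}

The fundamental group of a closed three-manifold is virtually residually $p$
for all but finitely many primes $p$ \cite{AF}. The Klein bottle group is not
residually $p$ for odd $p$, since in a group of odd order no nontrivial element
is conjugate to its inverse. Hence $M$ has a finite regular orientable cover
whose fundamental group contains no Klein bottle group. By geometrization,
being geometric and having a given Thurston type are unaffected by finite
covers; see \cite{AFW,Scott}.

In Sections~\ref{sec:limits}--\ref{sec:lower}, $M$ denotes such a
\emph{working cover}, assumed not to be of type $\RR^3$, $\Nil$, $\Sol$ or
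$\HH^3$. All its necks are copies of $\TT^2\times I$.

\subsection{Metrics with one or two Killing fields}\label{sub:killing}

Let $X$ be a nowhere vanishing Killing field of a three-dimensional metric. Put
$u=\log|X|$ and $e_0=X/|X|$, and let $e^0$ be the dual one-form. Let $h$ be the
quotient metric and $K$ its Gauss curvature. Put $f=de^0(e_1,e_2)$ for an
orthonormal frame of $X^\perp$; this is defined up to sign. With derivatives
taken in $h$,
\begin{equation}\label{eq:ric1}
\begin{split}
 \Ric(e_0,e_0)&=-\Delta u-|\nabla u|^2+\tfrac12f^2,\\
 \Ric|_{X^\perp}&=(K-\tfrac12f^2)h-\nabla^2u-du\otimes du,
\end{split}
\end{equation}
and $\Ric(e_0,\cdot)|_{X^\perp}$ has norm $\frac12|\nabla f+2f\nabla u|$. We
write
\[
 q=du\otimes du-\tfrac12|\nabla u|^2h,\qquad\text{so that}\qquad
 \dv q=(\Delta u)\,du.
\]
Suppose that all curvature derivatives are bounded and $|\nabla X|\leq C|X|$.
Then the identity $\nabla^2X=\Rm*X$ bounds $K$, $du$, $f$ and all their
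derivatives.

An $\RR^2$-invariant metric on $\RR^2\times I$ can be written as
$dr^2+G_{ij}(r)\,dy^idy^j$. The shape operator of the orbits is
$\Pi=\frac12G^{-1}G_r$. Put $H=\Tr\Pi$ and $w=\Tr\Pi^2$. The Ricci tensor has
no mixed part, its vertical part is $-\Pi_r-H\Pi$, and
\begin{equation}\label{eq:ric2}
 \Ric(\partial_r,\partial_r)=-H_r-w.
\end{equation}
Under \eqref{eq:nrf}, therefore,
\begin{equation}\label{eq:G}
 \partial_\tau\,dr=(H_r+w-\tfrac12)\,dr,\qquad
 \tfrac12G^{-1}\partial_\tau G=\Pi_r+H\Pi-\tfrac12.
\end{equation}
Differentiating $w$ gives the identity behind \cite[Lemma~3.3]{LS}:
\begin{equation}\label{eq:w}
 \partial_\tau z=\Delta z-z-2z^2-2|\Pi_r|^2,\qquad z=w-\tfrac12,
\end{equation}
where $\Delta=\partial_r^2+H\partial_r$.

We borrow two observations from the proofs of \cite[Lemmas~3.2
and~4.3]{Lott26}. Consider a point at distance at least one from the ends of
$I$. First, the Riccati equation $\Pi_r+\Pi^2+R(\cdot,\partial_r)\partial_r=0$
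bounds $|\Pi|$ in terms of the curvature, since a large eigenvalue would blow
up within unit distance in one of the two directions. Derivatives of $\Pi$ are
then bounded in terms of curvature derivatives. Second, the ball of radius two
about the point has volume at least $2\pi$, since it contains a flat unit disk
in every orbit within distance one.

\section{Blowdown limits}\label{sec:limits}

This section turns Bamler's decomposition into a description of the limit
flows, on which the approximate symmetries become exact.

\subsection{Noncollapsing and compactness}

\begin{lemma}[Noncollapsing of the universal cover]\label{lem:inj}
For large $\tau$, the injectivity radius of $(\widetilde M,\widetilde g_\tau)$
is bounded below by a positive constant.
\end{lemma}

\begin{proof}
Fix $\mu$. By volume comparison and \cite{CGT}, it suffices to find a ball of
radius three and definite volume within a bounded distance of each point of
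$\widetilde M$. Suppose that there is a neck. Then every point is within
distance $B+5$ of a point of a neck that is at distance at least two from its
ends. The universal cover of that neck embeds in $\widetilde M$, so the last
observation of Subsection~\ref{sub:killing} applies. If there is no neck, then
$\diam(M,g_\tau)<B$. In that case we use Guth's theorem \cite{Guth} that the
universal cover of a closed aspherical Riemannian manifold contains a unit ball
whose volume is at least a dimensional constant.
\end{proof}

Let $x_i\in M$ and $\tau_i\to\infty$. By \cite{Hamilton95,FY}, a subsequence of
$(\widetilde M,\widetilde g_{\tau_i+\tau},\widetilde x_i,\pi_1(M))$ converges
smoothly and equivariantly to $(N,g_\tau,x,\Gamma)$. Here $g_\tau$,
$\tau\in\RR$, is a complete normalized Ricci flow with the bounds of
Proposition~\ref{prop:III} and Lemma~\ref{lem:inj}, and $\Gamma$ is a closed
group of isometries of every $g_\tau$. The spaces $(M,g_{\tau_i},x_i)$ converge
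to $Y=(N,g_0)/\Gamma$.

We call $(N,g_\tau,x,\Gamma)$ a \emph{blowdown limit} and $\dim Y$ its
\emph{dimension}. Moving the basepoint or shifting time gives another blowdown
limit of the same dimension. A limit of blowdown limits is a blowdown limit, by
a diagonal argument.

\subsection{The three possible dimensions}

\begin{proposition}[Structure of blowdown limits]\label{prop:structure}
Consider a blowdown limit along $(x_i,\tau_i)$.
\begin{enumerate}
\item Suppose that $\dim Y\leq1$. For every $\mu$, the distance from $x_i$ to
the $\mu$-pieces tends to infinity. Moreover, $N=\RR^2\times\RR$, the group
$\Gamma=\RR^2$ acts by translations, and loops at $x_i$ of length $o(1)$
generate a copy of $\ZZ^2$ in $\pi_1(M)$.
\item Suppose that $\dim Y\geq2$. For every $R$ there is $\mu$ such that
$B_{\tau_i}(x_i,R)$ lies in a $\mu$-piece for large $i$. The piece is
hyperbolic if $\dim Y=3$ and Seifert if $\dim Y=2$.
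\item Suppose that $\dim Y=2$. Then the identity component $\Gamma^0$ is
isomorphic to $\RR$ and acts freely. At all times its generator satisfies
$|\nabla X|\leq C|X|$, and the orbifold $N/\Gamma$ has area at most $A_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\proofstep{Step 1. A nearby piece determines the dimension.}

Suppose that, for some fixed $\mu$, a $\mu$-piece stays within a bounded
distance of $x_i$. If it is hyperbolic, the sequence is noncollapsed and
$\dim Y=3$. If it is Seifert, it contains noncontractible fibers of diameter
$o(1)$, so $\dim Y\leq2$.

In the Seifert case, a lifted fiber that meets a ball of radius $s\leq1$ in
$\widetilde M$ is a proper line. It therefore has length at least $s$ in the
concentric ball of radius $2s$. By the coarea formula, the part of the piece in
an $s$-ball of $M$ projects to a set of area at most $Cs^2$ in the base. Thus
at least $a/(Cs^2)$ such balls are needed to cover the piece, and $\dim Y=2$.

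\proofstep{Step 2. Prove (1) and (2).}

If $\dim Y\leq1$, Step~1 shows that the pieces recede for every $\mu$. Choose
$\mu_i\to0$ so slowly that $B_{\tau_i}(x_i,1/\mu_i)$ lies in a $\mu_i$-neck. On
the universal cover of this neck, write $g'_{\tau_i}=dr^2+G_i(r)$ with
$r(x_i)=0$ and $G_i(0)$ the identity. The bounds on $\Pi$ give smooth
subconvergence to an invariant metric on $\RR^2\times\RR$. They also show that
projecting a short path to an orbit changes its length by a bounded factor.
Hence the intrinsic diameter of the orbit through $x_i$ tends to zero, and its
period lattice converges to $\RR^2$. This proves (1).

If the first assertion of (2) fails, then along a subsequence there are
$\mu_i$-necks, with $\mu_i\to0$, that meet $B_{\tau_i}(x_i,R)$. Unit balls
inside these necks converge to an interval that is open in $Y$. This is
impossible, since the principal orbits of $\Gamma$ are dense. The second
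assertion follows from Step~1.

\proofstep{Step 3. Prove (3).}

The orbits of $\Gamma$ have dimension at most one. Two Killing fields that are
pointwise proportional are linearly dependent, so $\dim\Gamma=1$. If $\Gamma^0$
were a circle, then for large $i$ the deck transformations close to $\Gamma^0$
would form a nontrivial finite group. Since $\pi_1(M)$ is torsion-free,
$\Gamma^0\cong\RR$. Its action is proper, hence free.

We now know that $\Gamma^0$ acts freely in every blowdown limit. Suppose that
$|X|/|\nabla X|$ tends to zero along a sequence of points and times. Recenter
there and scale $X$ so that $|\nabla X|=1$. In the limit, a nontrivial
one-parameter subgroup has a fixed point, which is a contradiction.

Finally, fix $R$ and choose $\mu$ as in (2) for the radius $3R$. Since the
fibers shrink, the $R$-balls in the base orbifolds converge to the $R$-ball in
$Y$. Their curvature is bounded below, so their areas converge \cite{BGP}. Thus
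$Y$ has area at most $A_0$. Shifting time gives the same bound at every $\tau$.
\end{proof}

\section{Rigidity of two-dimensional limits}\label{sec:rigidity}

This section identifies the two-dimensional limits. The area bound takes the
place of the diameter bound assumed in \cite{Lott10}.

\begin{theorem}[Two-dimensional limits are hyperbolic]\label{thm:rigidity}
In a two-dimensional blowdown limit, $N=\HH^2\times\RR$ and
$g_\tau=2g_{\HH^2}+e^{-\tau}dz^2$. The group $\Gamma^0$ translates the second
factor, and $Y$ is a complete orbifold of curvature $-\frac12$ and finite area.
\end{theorem}

\begin{proof}
Use the notation of Subsection~\ref{sub:killing} for the generator $X$ of
$\Gamma^0$. The quantities $du$, $f^2$ and $K$ descend to $Y$. They and their
derivatives are bounded uniformly in $\tau$. All integrals below are over $Y$.
Since $Y$ is complete and has finite area, a bounded vector field with bounded
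divergence has total divergence zero. This justifies each integration by parts.

\proofstep{Step 1. Construct a bounded potential.}

Put $S=2K-|\nabla u|^2-\frac12f^2$. At each time we solve
\begin{equation}\label{eq:phi}
 \phi=1+S+2\Delta\phi-|\nabla\phi|^2.
\end{equation}
Regard this as an equation on $N$, which has bounded geometry, with
$\Delta=\Delta_N-\nabla u\cdot\nabla$. For $v=e^{-\phi/2}$ it reads
$-4\Delta v+(1+S+2\log v)v=0$. Small positive constants are subsolutions and
large constants are supersolutions. Solving on an exhaustion gives a solution
$\phi$ that is bounded, with all its derivatives, uniformly in $\tau$.

The difference of two bounded solutions satisfies a linear equation with
bounded coefficients and zeroth-order coefficient $-1$. The maximum principle
gives uniqueness, so $\phi$ is $\Gamma$-invariant. The linearization
$2\Delta-2\nabla\phi\cdot\nabla-1$ is invertible on H\"older spaces of bounded
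functions. By the implicit function theorem, $\phi$ depends smoothly on $\tau$
in these spaces. Put
\[
 dm=e^{-\phi}dA,\qquad Z(\tau)=\int dm\leq CA_0.
\]

The number $a_*=-2\int K\,dA$ is independent of $\tau$, because
$\partial_\tau(K\,dA)$ is a divergence. Integrating \eqref{eq:phi} against $dA$
gives
\begin{equation}\label{eq:defect}
 Z-a_*=\int\Bigl(e^{-\phi}-1+\phi+|\nabla\phi|^2+|\nabla u|^2
 +\tfrac12f^2\Bigr)dA\geq0.
\end{equation}

\proofstep{Step 2. Derive the monotonicity formula.}

Equation \eqref{eq:phi} says that $\phi$ is a critical point of
\[
 \mathcal Z(g,\phi)=\int\bigl(\phi-S-|\nabla\phi|^2\bigr)e^{-\phi}dA,
\]
and the critical value is $Z$. To differentiate $Z$ in the direction of an
invariant variation $\dot g$, we may therefore vary $\phi$ as we like. We keep
$dm$ fixed, so that $\dot\phi=\frac12\langle\dot g,h\rangle$, where
$h=g-e^0\otimes e^0$.

Put $\psi=\phi+u$. By \eqref{eq:ric1}, the weighted scalar curvature of
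$(N,g,e^{-\psi}d\vol)$ is
\[
 R_N+2\Delta_N\psi-|\nabla\psi|^2=S+2\Delta\phi-|\nabla\phi|^2,
\]
whose integral against $dm$ is $\int(S+|\nabla\phi|^2)\,dm$. When the weighted
measure is fixed, the variation of the weighted scalar curvature is
$-\langle\dot g,\Ric+\nabla_N^2\psi\rangle$ plus a weighted divergence
\cite{Perelman}. Hence
\[
 \dot Z=\int\langle\dot g,T\rangle\,dm,\qquad
 T=\Ric+\nabla_N^2\psi+\tfrac12h.
\]
The flow of $\nabla\psi$ commutes with $\Gamma$ and does not change $Z$. Along
\eqref{eq:nrf} we may thus take
$\dot g=-2\Ric-g-2\nabla_N^2\psi=-2T-e^0\otimes e^0$. With
$\Delta_\phi=\Delta-\nabla\phi\cdot\nabla$, equation \eqref{eq:ric1} gives
\begin{equation}\label{eq:T}
\begin{split}
 T(e_0,e_0)&=\tfrac12f^2-\Delta_\phi u,\\
 T|_{X^\perp}&=(K+\tfrac12-\tfrac12f^2)h-du\otimes du+\nabla^2\phi.
\end{split}
\end{equation}
Since $\int\Delta_\phi u\,dm=0$, we obtain Lott's monotonicity formula in the
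form
\begin{equation}\label{eq:mono}
 \frac{dZ}{d\tau}=-\int\bigl(2|T|^2+\tfrac12f^2\bigr)\,dm.
\end{equation}

\proofstep{Step 3. Evaluate the backward limit.}

As $Z$ is bounded, there are times $\sigma_k\to-\infty$ at which
$\int(|T|^2+f^2)\,dA\to0$. Taking the trace in \eqref{eq:T} and using
\eqref{eq:phi} gives
\[
 \phi-\Delta_\phi\phi=\Tr\bigl(T|_{X^\perp}\bigr)+\tfrac12f^2.
\]
Multiply by $\phi$ and integrate against $dm$. This shows that
$\int(\phi^2+|\nabla\phi|^2)\,dA\to0$ along $\sigma_k$. Next, pair the second
line of \eqref{eq:T} with the traceless tensor $q$ and integrate by parts:
\[
 \tfrac12\int|\nabla u|^4dA=-\int\langle q,T\rangle\,dA
 -\int\Delta u\,\langle\nabla u,\nabla\phi\rangle\,dA\longrightarrow0.
\]
The areas are bounded, so \eqref{eq:defect} now gives $Z(\sigma_k)\to a_*$.
Since $Z$ is nonincreasing and at least $a_*$, it equals $a_*$ at all times. By
\eqref{eq:defect}, the quantities $\phi$, $du$ and $f$ vanish. Thus $X$ is
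parallel, and \eqref{eq:phi} gives $K=-\frac12$.

\proofstep{Step 4. Show that $N$ is simply connected.}

Fix $R$. By Proposition~\ref{prop:structure}(2), the ball $B_{\tau_i}(x_i,3R)$
lies in a Seifert $\mu$-piece $W_i$. These pieces have bounded diameter, so for
a suitable $\mu'$ the unit neighborhood of $W_i$ lies in a Seifert $\mu'$-piece
$W_i'$. Let $\widetilde W_i\subset\widetilde W_i'$ be the lifts that contain
$\widetilde x_i$. Both are simply connected. Let $U_i$ be the image of
$\widetilde W_i$ in the contractible surface $\widetilde W_i'/\RR$, and let
$\bar x_i$ be the image of $\widetilde x_i$.

By \eqref{eq:V}, the generators of the $\RR$-actions subconverge, after
scaling, to a nonzero Killing field. Its orbits project to points of $Y$, so it
is a constant multiple of $X$. Hence the curvature of $\widetilde W_i'/\RR$
tends to $-\frac12$ uniformly on $U_i$.

A simple loop in the $2R$-ball about $\bar x_i$ lifts to a loop in
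$\widetilde W_i$. It is therefore contractible in $U_i$, and the disk that it
bounds lies in $U_i$. By Gauss--Bonnet, it is not a geodesic loop. So the
injectivity radius at $\bar x_i$ is at least $R$. As $X$ is parallel, the
$R$-ball in $N$ is isometric to that in $\HH^2\times\RR$ with the metric
$2g_{\HH^2}+dz^2$. Since $R$ is arbitrary, the theorem follows; the dependence
on $\tau$ is read off from \eqref{eq:nrf}.
\end{proof}

\section{Decay along the necks and the upper diameter bound}\label{sec:necks}

This section proves that normalized distances grow at most linearly in $\tau$.
We first compare the flow with its torus average, then estimate the growth of
distances, and finally show that the errors are integrable.

Fix $\mu=1/100$ and choose a decomposition at each large time. No compatibility
between different times is assumed. Let $\cK_\tau$ be the union of the pieces.
For $p=(x,\tau)$, put
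\[
 \rho(p)=\min\{d_\tau(x,\cK_\tau),\tau\},\qquad
 \cQ_R(p)=B_\tau(x,R)\times[\tau-R,\tau].
\]
The \emph{width} $\omega(p)$ is the infimum of the numbers $s$ such that the
loops at $x$ of $g_\tau$-length at most $s$ generate a noncyclic subgroup of
$\pi_1(M,x)$. If $x$ is in a neck, let $w(p)$ be the squared norm, with respect
to $g_\tau$, of the second fundamental form of the orbit through $x$.

\subsection{Local models}

\begin{lemma}[Points far from the pieces]\label{lem:deep}
A blowdown limit along $p_i=(x_i,\tau_i)$ is one-dimensional if and only if
$\rho(p_i)\to\infty$. Consequently, for every $R$:
\begin{enumerate}
\item $\omega(p)\to0$ and $\inf_{\cQ_R(p)}\rho\to\infty$ as $\rho(p)\to\infty$;
\item there is $C_R$ such that $d_\tau(x,\cK_\tau)\leq C_R$ whenever $\tau$ is
large, $|\sigma-\tau|\leq R$ and $x\in\cK_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
One direction is Proposition~\ref{prop:structure}(1). If $\rho(p_i)\to\infty$,
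then loops of bounded length at $x_i$ lie in a neck and commute. This excludes
dimension three, in which $x_i$ would lie in a hyperbolic piece of bounded
diameter for some smaller $\mu$. It also excludes dimension two, in which
Theorem~\ref{thm:rigidity} would make $\Gamma/\Gamma^0$ an abelian lattice in
the isometry group of $\HH^2$. The two consequences follow by contradiction,
since bounded changes of basepoint and time preserve the dimension of a limit.
\end{proof}

Suppose that $\rho(p)$ is large, where $p=(x,\tau)$. On the universal cover of
the time-$\tau$ neck through $x$, choose coordinates in which
$g'_\tau=dr^2+G(r)$, with $r(x)=0$ and $G(0)$ the identity. For
$\sigma\leq\tau$, let $\bar g_\sigma$ be the average of $g_\sigma$ over this
one torus action. Let $\bar w$ be the function $w$ of
Subsection~\ref{sub:killing} for $\bar g_\sigma$.

\begin{lemma}[The width controls the symmetry error]\label{lem:model}
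Fix $R\geq1$. If $\rho(p)$ is large enough, then the following hold on
$\cQ_R(p)$.
\begin{enumerate}
\item In these coordinates, $g_\sigma$, $g_\sigma^{-1}$ and
$\partial_\sigma g_\sigma$ are bounded by $C_R$ in $C^{11}$. The tensors
$g_\sigma-\bar g_\sigma$ and $\partial_\sigma(g_\sigma-\bar g_\sigma)$ are
bounded by $C_R\,\omega(p)$ in $C^{10}$.
\item The width $\omega$ is within a factor of two of the second successive
minimum $\lambda_2$ of the period lattice of the flat $\bar g_\sigma$-orbit.
\item $|w-\bar w|\leq C_R\,\omega(p)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds on $\Pi$ control $G^{\pm1}$ in $C^{20}$ for $|r|\leq3R$. These
bounds pass to $g_\tau$, and then to $g_\sigma$ by integrating \eqref{eq:nrf}
and using Proposition~\ref{prop:III}. Projecting short loops at $x$ to the
orbit through $x$ shows that the period lattice has two independent vectors of
Euclidean length at most $C\omega(p)$. A periodic function then differs from
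its average by at most $C\omega(p)$ times its $C^1$-norm. This proves (1).
Projection along the horizontal curves of $\bar g_\sigma$ increases the lengths
of short loops by at most a factor $1+o(1)$, which proves (2).

For (3), let $(x',\sigma)\in\cQ_R(p)$. We must compare the torus actions chosen
at the times $\tau$ and $\sigma$. Their period lattices are the same subgroup
of $\pi_1(M,x')$, namely the one generated by loops of length at most one.
Choose a basis $\gamma_1,\gamma_2$ that is reduced for the
$\bar g_\sigma$-orbit through $x'$. Its lengths satisfy $l_k\leq C_R\omega(p)$,
and its angle lies in $[\pi/3,2\pi/3]$.

Let $V_k$ and $V_k'$ be the vector fields of the two actions whose time-one
maps on the cover equal $\gamma_k$. On a ball of radius $c_R$, both are bounded
by $C_Rl_k$ in $C^2$, by (1) applied at $p$ and at $(x',\sigma)$. By Taylor's
formula, both differ from the field $y\mapsto\exp_y^{-1}(\gamma_ky)$ by
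$O(l_k^2)$. Interpolation gives $\|V_k-V_k'\|_{C^1}\leq C_Rl_k^{3/2}$. The
second fundamental form of an orbit is a smooth function of the one-jets of the
uniformly independent fields $V_1/l_1$ and $V_2/l_2$. Together with (1), this
proves (3).
\end{proof}

In particular, $w$ is bounded where $\rho$ is large. If $\rho(p_i)\to\infty$,
the averaged flows subconverge in these coordinates to a flow of the kind
considered next.

\begin{lemma}[A Liouville theorem]\label{lem:liouville}
Let $g_\tau$, $\tau\leq0$, be a complete $\RR^2$-invariant normalized Ricci
flow on $\RR^2\times\RR$ with uniformly bounded curvature. Then
$w\leq\frac12$. Moreover, for every $\alpha\in(\RR^2)^*$, the function
$|\alpha|^2=G^{ij}\alpha_i\alpha_j$ has infimum zero over space and time.
\end{lemma}

\begin{proof}
The function $z=w-\frac12$ is bounded. The maximum principle and \eqref{eq:w}
give $\sup z(\tau)\leq Ce^{\sigma-\tau}$ for all $\sigma<\tau$, so $z\leq0$.

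Suppose that $\inf|\alpha|>0$. Recenter along a minimizing sequence, normalize
$G$ to be the identity at the center, and pass to a limit. We may then assume
that the infimum is attained at time zero. Let $\xi=G^{-1}\alpha/|\alpha|$,
which is a unit vector. From $G_r=2G\Pi$ and \eqref{eq:G}, at the minimum point
we have
\begin{align*}
 0&=|\alpha|^{-2}\partial_r|\alpha|^2=-2\langle\Pi\xi,\xi\rangle,\\
 0&\leq|\alpha|^{-2}\partial_r^2|\alpha|^2
   =4|\Pi\xi|^2-2\langle\Pi_r\xi,\xi\rangle,\\
 0&\geq|\alpha|^{-2}\partial_\tau|\alpha|^2=1-2\langle\Pi_r\xi,\xi\rangle.
\end{align*}
Since $\Pi$ is symmetric, the first line implies $2|\Pi\xi|^2\leq w$. Hence
\[
 \tfrac12\leq\langle\Pi_r\xi,\xi\rangle\leq2|\Pi\xi|^2\leq w\leq\tfrac12.
\]
So $z$ attains its maximum value zero at this point. There \eqref{eq:w} forces
$\Pi_r=0$, which contradicts the first inequality.
\end{proof}

\subsection{Growth of distances}

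Fix a large $\rho_0$ and put
\[
 \Phi(s)=\sup\bigl\{(w(p)-\tfrac12)_++\omega(p)^{1/2}:
 \rho(p)\geq\max\{s,\rho_0\}\bigr\},
\]
with $\sup\emptyset=0$. This function is bounded and nonincreasing. By the
three preceding lemmas, $\Phi(s)\to0$ as $s\to\infty$.

\begin{lemma}[Distance inequality]\label{lem:distance}
For $x,x'\in M$ and large $\tau$, the upper right derivative of
$L=d_\tau(x,x')$ satisfies
\begin{equation}\label{eq:distance}
 \frac{d^+L}{d\tau}\leq C\Bigl(1+\int_0^L\Phi(s)\,ds+\Phi(\tau)L\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta:[0,L]\to M$ be a minimizing unit-speed geodesic from $x$ to $x'$.
The left side is at most $\int_0^L(-\Ric(\dot\beta,\dot\beta)-\frac12)\,ds$.
Let $k$ bound the number of pieces. The parameters at which $\beta$ is within
distance $s$ of a given piece lie in an interval of length $B+2s$. Removing
these intervals for $s=\rho_0$ changes the integral by a bounded amount. It
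leaves at most $k+1$ segments, each contained in one neck.

On such a neck let $\bar g$ be the average of $g_\tau$, let $\bar r$ be
arclength on its quotient, and let $\varphi$ be the logarithm of the area of
its orbits. The first two derivatives of $\varphi$ are bounded. Since
$\varphi_{\bar r}=H$, equation \eqref{eq:ric2} and Lemma~\ref{lem:model} give
\[
 (\Ric+\nabla^2\varphi)(\partial_{\bar r},\partial_{\bar r})
 =-w+O(\omega^{1/2}).
\]

On a unit subsegment of $\beta$, the width varies by a bounded factor. The
endpoints can be joined by a horizontal segment followed by a path of length
$O(\omega)$ in an orbit. By minimality, $\bar r$ changes by at least
$1-C\omega$ along the subsegment. The vertical part of $\dot\beta$ therefore
has $L^2$-norm at most $C\omega^{1/2}$ there. The term
$\nabla^2\varphi(\dot\beta,\dot\beta)=(\varphi\circ\beta)''$ has bounded
integral over each of the $k+1$ segments. Summing over the unit subsegments
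gives
\[
 \frac{d^+L}{d\tau}\leq C+C\int_0^L\Phi\bigl(\rho(\beta(s),\tau)\bigr)\,ds.
\]
The integrand is at most $\Phi(d_\tau(\beta(s),\cK_\tau))+\Phi(\tau)$. The set
on which $d_\tau(\beta,\cK_\tau)\leq s$ has measure at most $k(B+2s)$, so
rearrangement gives \eqref{eq:distance}.
\end{proof}

\begin{lemma}[Iteration]\label{lem:iteration}
Let $F\geq0$ be bounded where $\rho$ is large. Suppose that, for some $R$, $C$
and $k>0$,
\[
 F(p)\leq\tfrac12\sup_{\cQ_R(p)}F+C\rho(p)^{-k}
\]
whenever $\rho(p)$ is large. Then $F=O(\rho^{-k})$.
\end{lemma}

\begin{proof}
We first claim that $\inf_{\cQ_R(p)}\rho\geq(1-o(1))\rho(p)$ as
$\rho(p)\to\infty$. Let $p=(x,\tau)$ and $(x',\sigma)\in\cQ_R(p)$. Let $x''$ be
a point of $\cK_\sigma$ that is nearest to $x'$ at time $\sigma$. By
Lemma~\ref{lem:deep}(2), $d_\tau(x',x'')\geq\rho(p)-R-C_R$. The metrics are
uniformly equivalent on $[\sigma,\tau]$, so the distance $L$ between these two
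points is large throughout that interval. Since $\Phi\to0$,
\eqref{eq:distance} gives $d^+\log L/d\tau\leq o(1)$ there. Hence
$d_\sigma(x',\cK_\sigma)\geq(1-o(1))\rho(p)$. Also $\sigma\geq\rho(p)-R$, and
the claim follows.

Choose $\theta\in(0,1)$ with $\theta^{-k}\leq\frac32$, and put
$\Psi(s)=s^k\sup\{F:\rho\geq s\}$. For large $s$, the claim and the hypothesis
give $\Psi(s)\leq\frac34\Psi(\theta s)+C$. Since $\Psi$ is locally bounded, it
is bounded.
\end{proof}

\subsection{Decay of the errors}

\begin{proposition}[Neck decay and linear growth]\label{prop:upper}
We have $\omega=O(\rho^{-4})$ and $(w-\frac12)_+=O(\rho^{-2})$. Consequently,
$\diam(M,g_\tau)\leq C\tau$ for large $\tau$.
\end{proposition}

\begin{proof}
\proofstep{Step 1. Estimate the width.}

We claim that, for some $R$, one has
$\omega(p)\leq\frac12\sup_{\cQ_R(p)}\omega$ whenever $\rho(p)$ is large.
Otherwise there are points $p_i$ with $\rho(p_i)\to\infty$ and
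$\omega\leq2\omega(p_i)$ on $\cQ_i(p_i)$. Let $\alpha_i$ be a shortest nonzero
vector in the dual of the period lattice at $p_i$. For every planar lattice,
the length $\lambda_1^*$ of a shortest dual vector satisfies
$1\leq\lambda_1^*\lambda_2\leq2/\sqrt3$. By Lemma~\ref{lem:model}(2), the
covector $\omega(p_i)\alpha_i$ has bounded norm at $p_i$. On each fixed
$\cQ_R(p_i)$ its norm is at least $\frac14$ for large $i$. A subsequential
limit contradicts Lemma~\ref{lem:liouville}. The claim and
Lemma~\ref{lem:iteration} give $\omega=O(\rho^{-4})$.

\proofstep{Step 2. Estimate the second fundamental form.}

Let $p=(x,\tau)$ and $\bar z=\bar w-\frac12$. By Lemma~\ref{lem:model}(1), the
invariant family $\bar g_\sigma$ solves \eqref{eq:nrf} up to an error of size
$C_R\omega(p)$ in $C^1$. The function $\bar w$ depends only on the one-jet of
the metric. Hence \eqref{eq:w} gives
\[
 (\partial_\sigma-\Delta_{g_\sigma}+1)\bar z\leq C_R\,\omega(p)
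\]
on the cylinder $\{|r|\leq R/2\}\times[\tau-1,\tau]\subset\cQ_R(p)$. There
$|\nabla r|+|\nabla^2r|\leq C$, so $b=4r^2/R^2$ satisfies
$|\Delta b|\leq C_1/R$ with $C_1$ independent of $R$. Let $m$ be the supremum
of $\bar z_+$ on the cylinder. The maximum principle gives
\[
 \bar z\leq m\bigl(e^{\tau-1-\sigma}+b+C_1/R\bigr)+C_R\,\omega(p).
\]
Choose $R$ with $e^{-1}+C_1/R\leq\frac12$ and evaluate at $p$. By
Lemma~\ref{lem:model}(3) and Step~1, the function $F=(w-\frac12)_+$ satisfies
the hypothesis of Lemma~\ref{lem:iteration} with $k=2$.

\proofstep{Step 3. Integrate the distance inequality.}

We now have $\Phi(s)=O(s^{-2})$. So \eqref{eq:distance} becomes
$d^+L/d\tau\leq C+C\tau^{-2}L$, uniformly in the two points. Gr\"onwall's
inequality gives $L\leq C\tau$.
\end{proof}

\section{The lower diameter bound for nongeometric manifolds}\label{sec:lower}

An incompressible torus forces exponential collapse somewhere. We show that, if
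the normalized diameter is sublinear, the collapse produces a normal cyclic
subgroup of $\pi_1(M)$.

\begin{proposition}[Linear lower bound]\label{prop:lower}
If $M$ is not geometric, then $\diam(M,g_\tau)\geq c\tau$ for large $\tau$.
\end{proposition}

\begin{proof}
Suppose instead that $D_i=\diam(M,g_{\tau_i})=o(\tau_i)$ along a sequence
$\tau_i\to\infty$.

\proofstep{Step 1. The volume is exponentially small.}

Since $M$ is not a single piece, it contains an incompressible torus. Let
$\mathfrak a(t)$ be the least $g(t)$-area in its homotopy class. The scalar
curvature is at least $-\frac3{2t}$, so Hamilton's minimal surface argument
\cite[Section~11]{Hamilton99} gives $d^+\mathfrak a/dt\leq\frac3{4t}\mathfrak a$.
The least $g_\tau$-area is therefore $O(e^{-\tau/4})$. By Loewner's systolic
inequality, $M$ has a noncontractible loop of length $l\leq Ce^{-\tau/8}$.

This loop has infinite order. The unit ball about a point on it is thus covered
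at least $\lfloor1/l\rfloor$ times by a ball of radius two in $\widetilde M$,
and has volume at most $Cl$. Volume comparison gives, for large $i$,
\[
 \vol(M,g_{\tau_i})\leq Ce^{CD_i-\tau_i/8}\leq e^{-\tau_i/9}.
\]

\proofstep{Step 2. Identify the deck transformations close to the identity.}

Choose $x_i$ in a piece and pass to a blowdown limit. By Step~1 and
Proposition~\ref{prop:structure}, it is two-dimensional, and for suitable $\mu$
the ball $B_{\tau_i}(x_i,3)$ lies in a Seifert $\mu$-piece $W_i$. The unit ball
about the image of $x_i$ in the base has area at least $c$, since these areas
converge. Let $\gamma_i$ be the regular fiber class and $V_i$ its generator. By
\eqref{eq:V} and the coarea formula, $|V_i|\leq C\vol(M,g_{\tau_i})$ on the
unit ball about $\widetilde x_i$. So $\gamma_i$ moves the points of that ball
by at most $Ce^{-\tau_i/9}$.

Conversely, suppose that $\beta_i\in\pi_1(M)$ moves the points of that ball by
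$o(1)$. We claim that $\beta_i\in\langle\gamma_i\rangle$ for large $i$. It
preserves $\widetilde W_i$, and it acts on $\widetilde W_i/\RR$ by an isometry
that tends to the identity. If this isometry were nontrivial, its order would
tend to infinity. Unboundedly many distinct powers would then move the image of
$\widetilde x_i$ by less than one. The area of the unit ball in the base would
tend to zero, which is a contradiction.

\proofstep{Step 3. The fiber subgroup is normal.}

The manifold $\widetilde M$ has bounded geometry. So an isometry that moves the
points of a unit ball by at most $\varepsilon$ moves those of the concentric
ball of radius two by at most $C\varepsilon$. Iterating, $\gamma_i$ moves the
points of $B(\widetilde x_i,2D_i+2)$ by at most $Ce^{CD_i-\tau_i/9}=o(1)$.

The elements $\beta$ that move $\widetilde x_i$ by at most $2D_i+1$ form a
symmetric generating set of $\pi_1(M)$. For each of them, Step~2 gives
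$\beta^{-1}\gamma_i\beta\in\langle\gamma_i\rangle$. Thus
$\langle\gamma_i\rangle$ is an infinite cyclic normal subgroup. A closed
orientable irreducible three-manifold with such a subgroup is Seifert fibered
\cite{CJ,Gabai}, hence geometric \cite{Scott}. This is a contradiction.
\end{proof}

\section{Splitting a Seifert manifold}\label{sec:split}

This section proves Theorem~\ref{thm:split}. The construction has two small
parameters: the change $\delta$ in the logarithm of the fiber length, and the
initial length $\lambda$ of the curves in $\mathcal C$. We choose $\delta$
first and then $\lambda\leq\delta^4$. The constants $c$ and $C$ in this section
do not depend on either parameter.

\subsection{The invariant flow and its initial data}

If $\Sigma$ is nonorientable, we work equivariantly over its orientation cover.
Ricci flow preserves invariance under the circle action, so we can write
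\[
 g_\tau=h+e^{2u-\tau}\vartheta^2,\qquad
 d\vartheta=\varphi\,dA,\qquad f=e^{u-\tau/2}\varphi,
\]
where $\vartheta$ is a connection form. This $u$ differs from that of
Subsection~\ref{sub:killing} by $\tau/2$, which does not affect
\eqref{eq:ric1}. As in \cite{List,LS}, we pull back by the flow of $-\nabla u$;
we call the result the \emph{modified gauge}. Put
\[
 P=2K+1-|\nabla u|^2-f^2.
\]
The vertical, horizontal and mixed parts of \eqref{eq:nrf} then give
\begin{equation}\label{eq:flow}
\begin{gathered}
 \partial_\tau u=\Delta u-\tfrac12f^2,\qquad
 \partial_\tau h=-Ph+2q,\\
 \partial_\tau(\varphi\,dA)=\dv(\nabla\varphi+2\varphi\nabla u)\,dA.
\end{gathered}
\end{equation}
In particular, $\partial_\tau dA=-P\,dA$ and
\begin{equation}\label{eq:f}
 \partial_\tau f=\Delta f+
 \bigl(-\tfrac12+P+2\Delta u-|\nabla u|^2-\tfrac12f^2\bigr)f.
\end{equation}
We also have
\begin{align*}
 \partial_\tau(2K)&=\Delta P+2KP+2\dv(\Delta u\,\nabla u),\\
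 \partial_\tau|\nabla u|^2&=P|\nabla u|^2-|\nabla u|^4
   +2\langle\nabla u,\nabla\Delta u-f\nabla f\rangle,
\end{align*}
and therefore
\begin{equation}\label{eq:P}
\begin{split}
 \partial_\tau P={}&\Delta P-P+P^2+2(\Delta u)^2+|\nabla u|^4\\
 &+f\bigl(fP+2\langle\nabla u,\nabla f\rangle-2\partial_\tau f\bigr).
\end{split}
\end{equation}
For $f=0$ this is the scalar curvature equation of \cite{List}.

Give each $\Sigma_j$ a complete metric of curvature $-\frac12$ and finite area.
Removing small horoball neighborhoods of the cusps leaves a compact connected
suborbifold $\Sigma_j^0$. The complement of $\Sigma^0=\bigcup_j\Sigma_j^0$ in
$\Sigma$ consists of one annulus around each curve of $\mathcal C$. Opening the
cusps to geodesics and gluing gives metrics $h^\lambda$ of curvature $-\frac12$
on $\Sigma$ with two properties. Every curve of $\mathcal C$ is a geodesic of
length $\lambda$. As $\lambda\to0$, the metrics converge to the chosen cusped
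metrics smoothly on compact subsets of $\Sigma\setminus\mathcal C$. For small
$\lambda$ the annuli are long, and their boundaries are uniformly strictly
convex.

At $\tau=0$ take $h=h^\lambda$, and choose $\vartheta$ so that $\varphi$ is
constant. Put $u=u_*+j\delta$ on the part of $\Sigma_j$ at distance at least
one from $\mathcal C$. Across each curve, interpolate by a fixed smooth
function of the signed distance. Take the constant $u_*$ so negative that
$|f|\leq\lambda$. At $\tau=0$ we then have
\begin{equation}\label{eq:initial}
 \|u-u_*\|_{C^k}\leq C_k\delta,\qquad |P|\leq C\delta^2,\qquad
 \int(|\nabla u|^2+P^2)\,dA\leq C\lambda.
\end{equation}

\begin{lemma}[Global pointwise bounds]\label{lem:pointwise}
If $\delta$ is small, the flow exists for all $\tau\geq0$ and satisfies
\[
 |f|\leq\lambda e^{-\tau/4},\qquad \|u-u_*\|_{C^2}\leq C\delta,\qquad
 |P|\leq C\delta^2.
\]
All derivatives of $K$, $du$ and $f$ are uniformly bounded.
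\end{lemma}

\begin{proof}
Consider an interval $[0,T]$ on which
\begin{equation}\label{eq:boot}
 |P|+|\nabla u|+|\nabla^2u|+|f|+|\nabla f|\leq\tfrac1{100}.
\end{equation}
By Subsection~\ref{sub:killing}, the curvature of $g_\tau$ is bounded there.
Its derivatives are bounded initially, and hence on $[0,T]$ by Shi's estimates.
Since $|\nabla X|/|X|\leq C(|\nabla u|+|f|)$, all derivatives of $K$, $du$ and
$f$ are bounded independently of $T$.

The coefficient of $f$ in \eqref{eq:f} is less than $-\frac14$, so
$|f|\leq\lambda e^{-\tau/4}$. By interpolation,
$\|f\|_{C^k}\leq C_k\lambda^{1/2}$. The maximum principle for the first
equation of \eqref{eq:flow} gives $|u-u_*|\leq C\delta$. The universal cover of
$(\Sigma,h)$ is a Hadamard surface of bounded geometry. Schauder estimates on
it, with \eqref{eq:initial}, give $\|u-u_*\|_{C^2}\leq C\delta$. Now
\eqref{eq:P} gives $|(\partial_\tau-\Delta+1-P)P|\leq C\delta^2$, and the
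maximum principle gives $|P|\leq C\delta^2$.

For small $\delta$ these estimates strictly improve \eqref{eq:boot}. They
therefore persist, and the curvature bound lets the flow continue for all time.
\end{proof}

In particular, $-1\leq K\leq-\frac14$. By Gauss--Bonnet, the area of $\Sigma$
is bounded.

\subsection{A trace inequality on the collars}

Fix $\eta>0$, independent of $\delta$ and $\lambda$, with the following
property. A metric within $\eta$ of $h^\lambda$ in $C^1(\Sigma^0)$ is
$2$-bilipschitz to it on $\Sigma^0$ and keeps the annuli strictly convex. Call
a time $\tau$ \emph{good} if
\[
 \|h(\tau)-h(0)\|_{C^1(\Sigma^0)}\leq\eta,\qquad
 \sup_{\Sigma^0}|u(\tau)-u(0)|\leq\delta/4.
\]
At a good time, each annulus contains a simple closed geodesic, which is the
shortest curve homotopic to its core. Let $\ell(\tau)$ be the total length of
these geodesics, and put $E=\int|\nabla u|^2dA$.

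\begin{lemma}[Energy and dissipation]\label{lem:trace}
At a good time,
\begin{equation}\label{eq:key}
 \delta^2\ell\leq CE,\qquad
 E\leq C\int(\Delta u)^2dA+C\delta^{-2}\int|\nabla u|^4dA.
\end{equation}
\end{lemma}

\begin{proof}
\proofstep{Step 1. Prove a trace inequality that is uniform in $\ell$.}

The geodesics cut $\Sigma$ into domains $\Omega_j\supset\Sigma_j^0$. Let
$\mathcal A$ be a half-annulus between a geodesic $\gamma$ and a component
$\gamma'$ of $\partial\Sigma_j^0$. Let $r$ be the distance to $\gamma$ within
the annulus. The annulus is convex and $K\leq-\frac14$, so $r$ is smooth on
$\mathcal A$ and $\Delta r\geq\frac12\tanh(r/2)$. The vector field
$\xi=(1+\min\{r,1\})\nabla r$ therefore satisfies $|\xi|\leq2$ and
$\dv\xi\geq\frac25$. For a smooth function $v\geq0$, the divergence theorem
applied to $v\xi$ gives
\[
 \tfrac25\int_{\mathcal A}v+\int_\gamma v
 \leq2\int_{\gamma'}v+2\int_{\mathcal A}|\nabla v|.
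\]

Let $m_j$ be the mean of $u$ on $\Sigma_j^0$, and take $v=|u-m_j|^p$ with
$p\in\{2,4\}$. Young's inequality gives $2|\nabla v|\leq\frac15v+C|\nabla u|^p$.
The Poincar\'e and trace inequalities hold on $\Sigma_j^0$ with uniform
constants, and they control the integral over $\gamma'$. Hence
\begin{equation}\label{eq:hardy}
 \int_{\Omega_j}|u-m_j|^p+\int_{\partial\Omega_j}|u-m_j|^p
 \leq C\int_{\Omega_j}|\nabla u|^p.
\end{equation}
Each geodesic bounds two different domains $\Omega_j$ and $\Omega_k$, and
$|m_j-m_k|\geq\delta/2$. Adding the boundary terms from the two sides gives
\begin{equation}\label{eq:jump}
 \delta^p\ell\leq C\int|\nabla u|^pdA,\qquad p=2,4.
\end{equation}
The case $p=2$ is the first assertion.

\proofstep{Step 2. Bound the energy.}

Let $\zeta$ be the minimum of $1$ and the distance to the geodesics. Since
$K\geq-1$, the set $\{\zeta<1\}$ has area at most $C\ell$. Integration by parts
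on each $\Omega_j$ gives
\[
 E=\int(1-\zeta)|\nabla u|^2-\sum_j\int_{\Omega_j}(u-m_j)
 \bigl(\zeta\Delta u+\langle\nabla\zeta,\nabla u\rangle\bigr).
\]
By Lemma~\ref{lem:pointwise}, $|u-m_j|+|\nabla u|\leq C\delta$. Using
\eqref{eq:hardy} with $p=2$, we find
$E\leq C\delta^2\ell+CE^{1/2}\|\Delta u\|_{L^2}$. Now absorb $E^{1/2}$ and
apply \eqref{eq:jump} with $p=4$.
\end{proof}

\subsection{Decay of the energy}

Let $\nu(x,\tau)$ be the area of the unit ball about $x$ in $(\Sigma,h(\tau))$.
By volume comparison,
\begin{equation}\label{eq:nu}
 |\log\nu(x,\tau)-\log\nu(x',\tau)|\leq C\bigl(1+d_{h(\tau)}(x,x')\bigr).
\end{equation}

\begin{proposition}[Exponential pinching]\label{prop:pinch}
There is $\kappa=c\delta^2$ such that, if $\lambda$ is small enough, every time
is good, $\ell(\tau)\leq Ce^{-\kappa\tau}$, and
\begin{equation}\label{eq:local}
 |P|+|\nabla P|+|\nabla u|+|\nabla^2u|+f^2
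 \leq C\bigl(\lambda e^{-\kappa\tau}/\nu\bigr)^{1/8}.
\end{equation}
\end{proposition}

\begin{proof}
From \eqref{eq:flow},
\[
 \frac{dE}{d\tau}=-\int\bigl(2(\Delta u)^2+|\nabla u|^4-f^2\Delta u\bigr)dA;
\]
compare \cite[Lemma~2.1]{LS}. From \eqref{eq:P} and $|P|\leq\frac1{100}$,
\[
 \frac d{d\tau}\int P^2dA\leq-\int P^2dA
 +\tfrac12\int\bigl((\Delta u)^2+|\nabla u|^4\bigr)dA+C\lambda e^{-\tau/4}.
\]
Thus $\mathcal E=E+\int P^2dA$ satisfies
\begin{equation}\label{eq:lyap}
 \frac{d\mathcal E}{d\tau}\leq
 -\tfrac12\int\bigl(P^2+(\Delta u)^2+|\nabla u|^4\bigr)dA+C\lambda e^{-\tau/4}.
\end{equation}

Suppose that all times in $[0,T]$ are good. By Lemma~\ref{lem:trace}, the right
side of \eqref{eq:lyap} is then at most
$-\kappa\mathcal E+C\lambda e^{-\tau/4}$, with $\kappa=c\delta^2\leq\frac18$.
With \eqref{eq:initial}, this gives $\mathcal E\leq C\lambda e^{-\kappa\tau}$
on $[0,T]$. The first inequality in \eqref{eq:key} gives the bound for $\ell$.

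Let $F$ be $|P|$ or $|\nabla u|$. It is uniformly bounded and Lipschitz, so
$F\geq F(x)/2$ on the ball of radius $cF(x)$ about $x$. By volume comparison,
that ball has area at least $cF(x)^2\nu(x)$. Hence $F^4\nu\leq C\mathcal E$.
Interpolating on unit balls against the uniform higher derivative bounds, and
using \eqref{eq:nu}, gives \eqref{eq:local} on $[0,T]$.

At good times $\nu\geq c$ on $\Sigma^0$. Integrating \eqref{eq:flow} and using
\eqref{eq:local}, we obtain
\[
 \|h(\tau)-h(0)\|_{C^1(\Sigma^0)}+\sup_{\Sigma^0}|u(\tau)-u(0)|
 \leq C\lambda^{1/8}/\kappa,\qquad\tau\in[0,T].
\]
Choose $\lambda$ so that the right side is less than
$\frac12\min\{\eta,\delta/4\}$. By continuity, every time is good.
\end{proof}

\subsection{Completion of the construction}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Undoing the gauge change and the normalization gives a Ricci flow for $t\geq1$.
Translating time so that it starts at $t=0$ affects none of the conclusions.
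The fibers have $g_\tau$-length $O(e^{-\tau/2})$.

\proofstep{Step 1. The diameter.}

On the geodesics $\nu\leq C\ell\leq Ce^{-\kappa\tau}$, while $\nu\geq c$ on
$\Sigma^0$. By \eqref{eq:nu}, the geodesics are at distance at least
$c\kappa\tau-C$ from $\Sigma^0$. Projection to the base does not increase
distances, so (1) follows.

\proofstep{Step 2. The limit pieces.}

Choose $x_j$ over a fixed interior point of $\Sigma_j^0$. In the modified gauge
its image moves with speed $|\nabla u|$. By \eqref{eq:local}, it stays in
$\Sigma_j^0$ if $\lambda$ is small. On the ball of any fixed radius about it,
\eqref{eq:nu} and \eqref{eq:local} show that $\partial_\tau h$ and $2K+1$ decay
exponentially. The pointed bases therefore converge, as $\tau\to\infty$, to a
complete orbifold of curvature $-\frac12$ and finite area. It contains
$\Sigma_j^0$. The adjoining half-annuli become cusps, since their geodesic
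boundaries recede to infinity. This proves (2).

\proofstep{Step 3. An inhomogeneous limit at a fixed point.}

In this step we use the original gauge, in which
$\partial_\tau h=-Ph+2q+2\nabla^2u$. Volume comparison and \eqref{eq:local}
give
\begin{equation}\label{eq:nudot}
 |\partial_\tau\log\nu(x,\tau)|\leq C\sup_{B(x,2)}|\partial_\tau h|
 \leq Ce^{-y/8},\qquad y=\log\nu(x,\tau)+\kappa\tau.
\end{equation}
So $y$ increases in time wherever it is large. For large $y_0$, the compact
sets $\{x:y(x,\tau)\leq y_0\}$ therefore shrink as $\tau$ increases. They
contain the geodesics, so they are nonempty and have a common point $x_*$. Then
$\nu(x_*,\tau)=O(e^{-\kappa\tau})$. By the first inequality in
\eqref{eq:nudot}, there are $\tau_i\to\infty$ with
$\sup_{B(x_*,2)}|\partial_\tau h|\geq c\kappa$ at time $\tau_i$.

By Lemma~\ref{lem:inj}, applied on a working cover, the lifted flows subconverge
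at a fixed point over $x_*$. The limit has a Killing field with $f=0$ and with
$u$ of bounded oscillation. It satisfies $|P|\leq C\delta^2$ for all
$\tau\in\RR$, and $\partial_\tau h\not\equiv0$.

Suppose that its time slices are homogeneous. By \eqref{eq:ric1}, $e_0$ spans
the only eigenline of $\Ric$ with eigenvalue near zero. This line field is
preserved by all isometries, so the geodesic curvature $|\nabla u|$ of its
leaves is constant on each slice. As $u$ is bounded on a complete slice,
$\nabla u=0$. Then $P$ is constant on each slice, and \eqref{eq:P} becomes
$dP/d\tau=P^2-P$. The only solution that is small for all $\tau\in\RR$ is
$P=0$. Thus $\partial_\tau h\equiv0$, which is a contradiction. This proves
(3).

\proofstep{Step 4. The Ricci curvature.}

Suppose that (4) fails. Then \eqref{eq:ric1} and Lemma~\ref{lem:pointwise} give
$\nabla^2u\leq C\delta^2h$ for large $\tau$. The oscillation of $u$ is at most
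$C\delta$, so Taylor's formula along geodesics gives
$|\nabla u|^2\leq C\delta^3$. The last term in \eqref{eq:key} is then at most
$C\delta E$ and can be absorbed. By \eqref{eq:lyap} and \eqref{eq:key},
$\ell=O(e^{-c\tau})$ with an exponent $c$ independent of $\delta$.

On the other hand, $|\partial_\tau h|\leq C\delta^2$ in the modified gauge, so
$\ell(\tau)\geq\ell(0)e^{-C\delta^2\tau}$. For small $\delta$ this is a
contradiction, which proves (4).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to combine the preceding results and to pass from the working cover
back to $M$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $M$ has type $\RR^3$, $\Nil$ or $\Sol$, only (1) is asserted, and it follows
from \cite[Theorem~1.1]{Lott26}. If $M$ has type $\HH^3$, then $t^{-1}g(t)$
converges to a metric of curvature $-\frac14$ \cite[Theorem~1.4(a)]{Bamler},
and all assertions follow.

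In the remaining cases, let $\widehat M\to M$ be the working cover of
Subsection~\ref{sub:cover}, and let $d$ be its degree. At each time,
$\diam M\leq\diam\widehat M\leq2d\diam M$ \cite[Lemma~9.2]{Lott26}. Parts (1)
and (2) thus follow from Propositions~\ref{prop:upper} and~\ref{prop:lower}.

Let $Y$ be as in (3). After passing to a subsequence, the lifted sequence on
$\widehat M$ has a blowdown limit with quotient $\widehat Y$. Then $Y$ is the
quotient of $\widehat Y$ by a finite group of isometries. If $\dim Y=1$, then
$\widehat Y$ is a line by Proposition~\ref{prop:structure}(1), so $Y$ is a line
or a ray. If $\dim Y=3$, the convergence is noncollapsed, and
Propositions~\ref{prop:structure}(2) and~\ref{prop:bamler}(3) give case (a). If
$\dim Y=2$, Theorem~\ref{thm:rigidity} gives case (b) and identifies every
subsequential limit of the flows on the common universal cover. Undoing the
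normalization turns $2g_{\HH^2}+e^{-\tau}dz^2$ into $2t\,g_{\HH^2}+dz^2$.

For (4), choose one point in each piece of the decomposition of $\widehat M$
fixed in Section~\ref{sec:necks}, and let $\mathcal P(t)$ be the image of these
points in $M$. The characterization of case (c) is Lemma~\ref{lem:deep}. If $M$
has type $\HH^2\times\RR$ or $\SLt$, there are no hyperbolic pieces, so case
(a) does not occur.
\end{proof}

\end{document}
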